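\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\e}{\mathsf e}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator*{\E}{\mathbf E}
\DeclareMathOperator{\ab}{ab}
\DeclareMathOperator{\val}{val}
\newcommand{\restate}[2]{\noindent{\bf Theorem \ref{#1} (restated).} {\sl #2}\medskip}

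\title{General systems of linear maps:\\ exact true complexity with polynomial bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
The Gowers norm $U^t$ controls a form in a linear system if the average over the system is small whenever the function placed at that form has small $U^t$ norm. We determine exactly when this happens, and we prove that control always comes with a polynomial bound. The result covers every system of linear forms on $\F_p^N$, in every characteristic. It also covers every system of linear maps of finite complexity on the Abelian groups of a given exponent, or of order coprime to a given integer.

Over $\F_p$ the criterion is a $p$-adic version of the tensor condition of Gowers and Wolf. This corrects a theorem of Hatami, Hatami and Lovett, and proves an inequality conjectured by Manners once its degree is corrected. For matrix coefficients the criterion is an equation in a nilpotent group, and we show that the usual functional equation cannot replace it.
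\end{abstract}

\section{Introduction}

Let $G$ be a finite Abelian group and let $L_0,\dots,L_m$ be linear forms in $k$ variables. Counting the corresponding configurations in subsets of $G$ leads to the average
\begin{equation}\label{eq:avg}
\Lambda(f_0,\dots,f_m)=\E_{X\in G^k}\ \prod_{i=0}^m f_i(L_iX),
\end{equation}
where $|f_i|\le1$. The true complexity problem asks for the least $t$ such that \eqref{eq:avg} is small whenever $\norm{f_0}_{U^t}$ is small, and for the dependence between these two quantities.

\paragraph{The conjecture of Gowers and Wolf.}
Gowers and Wolf \cite{GW1} conjectured that $U^t$ suffices when $L_0^{\otimes t},\dots,L_m^{\otimes t}$ are linearly independent, and they proved this on $\F_p^N$ for large $p$ \cite{GW2}. The integer case is due to Green and Tao \cite{GT} and Altman \cite{Alt}. The single-form version assumes only that $L_0^{\otimes t}$ lies outside the span of the other tensors. Hatami and Lovett \cite{HL} proved it when $p$ is large in terms of the Cauchy--Schwarz complexity. Hatami, Hatami and Lovett \cite[Section 3.3]{HHL} stated it for all $p$, as the application of their equidistribution theorem. These arguments use inverse theorems and regularity lemmas, and they do not give polynomial bounds.

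\paragraph{Polynomial bounds.}
Manners \cite[Theorem 1.1.5]{Man} proved that $|\Lambda|\le\norm{f_0}_{U^t}^c$ when all the tensors $L_i^{\otimes t}$ are independent; see \cite{CGS} for special systems. He conjectured the same inequality for a single form \cite[Conjecture 1.1.7]{Man}, and he obtained it under the extra assumption that all the tensors $L_i^{\otimes(t+1)}$ are independent \cite[Theorem 1.1.8]{Man}.

Theorem \ref{thm:prime} settles the single-form problem on $\F_p^N$ with no assumption on $p$ or on the forms. It identifies the least $t$ and gives a polynomial bound for that $t$. In small characteristic the tensor condition has to be lifted to the $p$-adic integers. Without this change the single-form statements in \cite{HHL} and \cite{Man} are false (Example \ref{ex:six}).

\paragraph{General systems.}
We deduce this from Theorem \ref{thm:main}, which allows matrix coefficients. It therefore includes linear forms over every finite field, and it also applies to groups such as $(\Z/4\Z)^N$ and to groups of unbounded exponent. It says that qualitative control, polynomial control, and the solvability of an equation in a nilpotent group are equivalent. It is natural to expect that the case $|\Lambda|=1$, which is a linear functional equation, already decides the matter (compare the question raised in \cite[Section 1.1]{Man}). This is true for linear forms over $\F_p$. Theorem \ref{thm:matrix} shows that for matrices it fails even qualitatively.

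\paragraph{Pure functions.}
The proof does not use the inverse theorem for the Gowers norms. In its place we show that a function with large $U^{D+1}$ norm has polynomial correlation with a function all of whose derivatives are structured of lower order (Theorem \ref{thm:pure}). These functions are relatives of the uniformly almost periodic functions of Tao \cite{Tao}, and we manipulate them much as symbols of nilcharacters are manipulated in \cite{GTZ}. We then lower the order of $f_1,\dots,f_m$ one step at a time, in the spirit of Peluse and Prendiville \cite{PP}, while leaving $f_0$ untouched. Each step enlarges the system so that the relations between its forms become sums of cubes. The model for this is the extension of weakly polynomial functions from high-rank varieties by Kazhdan and Ziegler \cite{KZ}.

\section{Notation and Preliminaries}

Let $\D$ be the closed unit disk, $\T=\mathbb R/\Z$ and $\e(x)=e^{2\pi ix}$. For a function $f$ on a finite Abelian group $V$, put $\Delta_hf(x)=f(x+h)\overline{f(x)}$ and $\norm f_{U^D}^{2^D}=\E_{x,h_1,\dots,h_D}\Delta_{h_1}\cdots\Delta_{h_D}f(x)$. We write $f^+=f$ and $f^-=\overline f$. A function $P:V\to\T$ has degree less than $t$ if all its $t$-fold additive derivatives vanish.

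Throughout, $R$ is one of the rings $\Z/q\Z$ $(q\ge2)$ or $\Z[1/q]$ $(q\ge1)$, and $G$ is a finite $R$-module. Thus $G$ has exponent dividing $q$ in the first case, and order coprime to $q$ in the second. A \emph{system} is a tuple $\cL=(L_0,\dots,L_m)$ of matrices $L_i\in R^{r_i\times k}$. We view $L_i$ as a map $G^k\to G^{r_i}$ and define $\Lambda=\Lambda_\cL$ by \eqref{eq:avg}, for functions $f_i:G^{r_i}\to\D$.

\begin{definition}
The system has \emph{finite complexity} if $m\ge1$ and $(L_i,L_j):R^k\to R^{r_i+r_j}$ is onto for all $i\ne j$. We say that $U^t$ \emph{controls} $L_0$ if for every $\varepsilon>0$ there is a $\delta>0$ such that, for all $G$ and all $f_i:G^{r_i}\to\D$, the bound $\norm{f_0}_{U^t}\le\delta$ implies $|\Lambda|\le\varepsilon$. It controls $L_0$ \emph{polynomially} if there is a $c>0$ such that $|\Lambda|\le\norm{f_0}_{U^t}^c$ for all such $G$ and $f_i$.
\end{definition}

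\subsection{Dual Functions}

A \emph{cylinder product} on $V^D$ is a function $b_1\cdots b_D$, where $b_j:V^D\to\D$ does not depend on the $j$-th variable. Let $\cD_D=\cD_D(V)$ be the set of $\eta:V\to\C$ for which $\eta(x_1+\dots+x_D)$ is a convex combination of cylinder products. This class and its closure under products appear in the work of Zhao \cite{Zhao}.

\begin{lemma}\label{lem:dual}
\begin{enumerate}
\item[(i)] $\cD_D$ is convex and contains the constants in $\D$. It is closed under products, conjugation, and composition with affine maps between finite Abelian groups.
\item[(ii)] If $b$ is a cylinder product, then $s\mapsto\E[b(x)\mid x_1+\dots+x_D=s]$ lies in $\cD_D$.
\item[(iii)] Every $\eta\in\cD_D(V^D)$ is itself a convex combination of cylinder products on $V^D$.
\item[(iv)] $|\E f\eta|\le\norm f_{U^D}$ for all $\eta\in\cD_D$ and all $f$.
\end{enumerate}
\end{lemma}
\begin{proof}
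Part (i) is immediate. The function in (ii), evaluated at $\sum x_j$, is the average of $b(x+\kappa)$ over all $\kappa$ with $\sum\kappa_j=0$. For (iii), write $x\in V^D$ as the sum of its $D$ coordinate vectors. Part (iv) follows from $D$ applications of the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Words}

For an Abelian group $B$, let $F(B)$ be the group generated by symbols $\gen b$, $b\in B$, subject only to $\gen0=1$. A homomorphism $L:B\to B'$ acts on $F(B)$ letter by letter, and it also acts on the group ring $\Z[B]$. Let $I\subset\Z[B]$ be the augmentation ideal. Its power $I^n$ is spanned by the \emph{$n$-cubes} $[b]\prod_{j=1}^n([h_j]-[0])$. The vertices of such a cube are the points $b+\omega\cdot h$, $\omega\in\{0,1\}^n$. The abelianization of $F(B)$ is the map $\ab:F(B)\to I$, $\gen b\mapsto[b]-[0]$. Note that $b\mapsto[b]-[0]$ is additive modulo $I^2$.

A \emph{string} is a finite sequence of signed letters $(b_j,\epsilon_j)\in B\times\{\pm1\}$, and its \emph{value} is the ordered product $\prod_j\gen{b_j}^{\epsilon_j}$. An \emph{$n$-cube of strings} is a family $v(\omega)$, $\omega\in\{0,1\}^n$, of strings with the same sequence of signs, in which every letter has the form $b+\omega\cdot h$.

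\begin{definition}
$F_n(B)$ is the set of values of $v(1,\dots,1)$, where $v$ ranges over the $n$-cubes of strings that have value $1$ at every other vertex.
\end{definition}

Concatenating and inverting cubes of strings shows that $F_n(B)$ is a normal subgroup, that $F=F_1\supseteq F_2\supseteq\cdots$, and that $[F_a,F_b]\subseteq F_{a+b}$. Homomorphisms $B\to B'$ map $F_n(B)$ into $F_n(B')$. Put $Q_n(B)=F(B)/F_n(B)$. For a map $g$ from $B$ to a group, let $\partial_hg(b)=g(b+h)g(b)^{-1}$.

\begin{lemma}\label{lem:words}
We have $\partial_{h_1}\cdots\partial_{h_n}\gen\cdot(b)\in F_n(B)$ and $\ab(F_n(B))=I^n$. The group $Q_n(B)$ is nilpotent. It is finitely generated, finite, or a finite $p$-group whenever $B$ is.
\end{lemma}
\begin{proof}
For the first assertion, replace $h_j$ by $\omega_jh_j$. These derivatives abelianize to the $n$-cubes. Conversely, taking the alternating sum of $\ab$ over a cube of strings gives $\ab(F_n)\subseteq I^n$. The commutator relation shows that $Q_n(B)$ is nilpotent, and its abelianization is $I/I^n$. Finally, $I^j/I^{j+1}$ is a quotient of $B^{\otimes j}$, and each lower central factor of a group is a quotient of a tensor power of its abelianization.
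\end{proof}

\section{Main Results}

\subsection{Pure Functions}

\begin{definition}
A function $\chi:V\to\C$ is \emph{$D$-pure} if $\Delta_h\chi\in\cD_D$ for every $h\in V$.
\end{definition}

Pure functions take values in $\D$. They are closed under products, conjugation and affine substitutions. The next lemma records two properties that they share with polynomial phases of degree $D$.

\begin{lemma}\label{lem:pure}
Let $\chi$ be $D$-pure. Then $|\E f\chi|\le\norm f_{U^{D+1}}$ for every $f$. Moreover $|\E\chi\eta|\cdot\chi\in\cD_D$ for every $\eta\in\cD_D$.
\end{lemma}
\begin{proof}
First, $|\E f\chi|^2=\E_h\E_x\Delta_hf(x)\Delta_h\chi(x)\le\E_h\norm{\Delta_hf}_{U^D}\le\norm f_{U^{D+1}}^2$. Second, $\overline{\E\chi\eta}\cdot\chi(x)=\E_h\overline{\Delta_h\chi(x)\,\eta(x+h)}$.
\end{proof}

\begin{theorem}\label{thm:pure}
For every $D\ge1$ there is a $C$ with the following property. If $V$ is a finite Abelian group, $0<\delta\le1/2$, and $f:V\to\D$ satisfies $\norm f_{U^{D+1}}\ge\delta$, then $|\E f\chi|\ge\delta^C$ for some $D$-pure $\chi$.
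\end{theorem}

The proof is in Section \ref{sec:pure}.

\subsection{Exact True Complexity}

Fix $t\ge1$ and a system $\cL$, and put $s=r_0t$. Let $E_1,\dots,E_t\in R^{r_0\times s}$ be the coordinate projections $(R^{r_0})^t\to R^{r_0}$, and set
\[
w_0=\partial_{E_1}\cdots\partial_{E_t}\gen\cdot(0)\in F_t(R^{r_0\times s}),\qquad\text{so that}\qquad\ab(w_0)=\prod_{j=1}^t([E_j]-[0]).
\]
Left multiplication by $L_i$ is a homomorphism $R^{k\times s}\to R^{r_i\times s}$.

\begin{definition}
A \emph{witness of order $n$} is a word $w\in F(R^{k\times s})$ such that
\[
\ab(L_0w)\equiv\ab(w_0)\pmod{I^{t+1}},\qquad L_iw\in F_n(R^{r_i\times s})\quad(1\le i\le m).
\]
\end{definition}

Informally, a witness takes $t$ derivatives at $L_0$ and is invisible at the other forms. For $n>t$ this condition lives in the nilpotent groups $Q_n(R^{r_i\times s})$, which are finite when $R$ is finite.

\begin{theorem}[Main theorem]\label{thm:main}
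Let $\cL$ be a system of finite complexity over $R$, and let $t\ge1$. The following are equivalent.
\begin{enumerate}
\item[(a)] $U^t$ controls $L_0$.
\item[(b)] $U^t$ controls $L_0$ polynomially.
\item[(c)] $\cL$ has a witness of order $\max(m,t+1)$.
\end{enumerate}
\end{theorem}

The proof is in Section \ref{sec:main}.

\begin{remark}
The exponent in (b) depends only on $R$, $\cL$ and $t$. Unlike \cite{Man}, we give no explicit value for it. Our proof uses Parseval's identity, so we do not address the part of Manners's conjecture that asks for a proof by Cauchy--Schwarz alone. For linear forms over a finite field, finite complexity is no restriction, since proportional forms can be merged. We do not know whether (a) implies (b) for general matrices without this hypothesis.
\end{remark}

\subsection{On the Conjectures of Gowers--Wolf and Manners}

Let $\tau:\F_p\to\Z_p$ be the Teichm\"uller lift to the $p$-adic integers. It is the multiplicative map determined by $\tau(a)^p=\tau(a)$ and $\tau(a)\equiv a\pmod p$.

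\begin{theorem}\label{thm:prime}
Let $p$ be any prime, let $L_0,\dots,L_m$ be any linear forms in $k$ variables over $\F_p$, and let $t\ge1$. The following are equivalent.
\begin{enumerate}
\item[(a)] $U^t$ controls $L_0$.
\item[(b)] $U^t$ controls $L_0$ polynomially.
\item[(c)] For every $N$, if $P_0,\dots,P_m:\F_p^N\to\T$ satisfy $\sum_iP_i(L_iX)\equiv0$, then $\deg P_0<t$.
\item[(d)] The vector $(1,0,\dots,0)\in\Z_p^{m+1}$ lies in the $\Z_p$-span of the vectors
\[
\big(\tau(L_i(x_1)\cdots L_i(x_t))\big)_{i=0}^m,\qquad x_1,\dots,x_t\in\F_p^k.
\]
\end{enumerate}
\end{theorem}

The proof is in Section \ref{sec:prime}. Modulo $p$, condition (d) says that $L_0^{\otimes t}$ is outside the span of the other tensors. If all the tensors are independent, then the span in (d) is all of $\Z_p^{m+1}$ by Nakayama's lemma, and we recover polynomial control in the setting of \cite[Theorem 1.1.5]{Man}. For large $p$, the tensor condition implies (a) by \cite{HL}, so Manners's conjectured inequality holds as stated. For small $p$ it does not.

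\begin{example}\label{ex:six}
Let $p=t=2$ and $k=6$, and identify forms with points $a\in\{0,1\}^6$. Let $Q(a)=a_1a_2+a_3a_4+a_5a_6\in\Z$ and $Z=\{a:Q(a)\text{ is even}\}$. Take $L_0=(1,1,0,0,0,0)$, and let the other forms be the nonzero points of $Z$. The quadratic form $Q\bmod2$ separates $L_0^{\otimes2}$ from the other tensors. Nevertheless $U^2$ does not control $L_0$.

Indeed, (d) would give a $\Z_2$-linear combination $u(a)$ of functions $\tau(a\cdot x_1)\tau(a\cdot x_2)$ that vanishes on $Z$ and equals $1$ at $L_0$. Since $\tau(a\cdot x)=\frac12\big(1-\prod_{j:x_j=1}(1-2a_j)\big)$, the coefficients of degree $j\ge2$ in the multilinear expansion of $u$ are divisible by $2^{j-2}$. Evaluating at the points of $Z$ of weights $1$, $2$ and $4$ shows that $u\equiv Q\pmod2$. So $u=Q+2v$, where $v\bmod2$ has degree at most $3$. Then $\sum_Zv\equiv\sum_a(1+Q(a))v(a)\equiv0\pmod2$, because the summand has degree less than $6$ modulo $2$. As $\sum_ZQ=18$, we get $0=\sum_Zu\equiv2\pmod4$, a contradiction.

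In the proof of the single-form theorem in \cite{HHL}, the last step needs a certain nonzero integer coefficient to be nonzero modulo $p$. This can fail for non-classical polynomials.
\end{example}

The implication from (c) to (a) does not extend to matrices. This is the reason for using non-commutative words in Theorem \ref{thm:main}.

\begin{theorem}\label{thm:matrix}
There is a system of finite complexity over $\F_2$ such that every solution of $\sum_iP_i(L_iX)\equiv0$ with values in $\T$ has $\deg P_0\le1$, but $U^2$ does not control $L_0$.
\end{theorem}

The proof is in Section \ref{sec:matrix}.

\section{Main Proofs}

When a parameter $0<\delta\le1/2$ is given, we call a quantity \emph{large} if its modulus is at least $\delta^{O(1)}$. Implied constants never depend on $\delta$, on the group or on the functions.

\subsection{Pure Functions: Proof of Theorem \ref{thm:pure}}\label{sec:pure}

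\restate{thm:pure}{If $f:V\to\D$ and $\norm f_{U^{D+1}}\ge\delta$, then $\E f\chi$ is large for some $D$-pure $\chi$.}

For $D=1$ a character will do, so let $d=D-1\ge1$. For $x\in V^d$, write $\Sigma x=x_1+\dots+x_d$ and
\[
\Delta_xf(y)=\Delta_{x_1}\cdots\Delta_{x_d}f(y)=f(y+\Sigma x)\,b(x,y),
\]
where $b$ is a product of $\D$-valued functions that each omit some $x_j$. We have $\E_x\norm{\Delta_xf}_{U^2}^4=\norm f_{U^{D+1}}^{2^{D+1}}$. Hence there are a set $S\subseteq V^d$ of large density and maps $\phi:V^d\to\widehat V$ and $c:V^d\to\D$ such that
\begin{equation}\label{eq:freq}
c(x)\E_yf(y+\Sigma x)\,b(x,y)\,\e(\phi(x)\cdot y)\ge\delta^{O(1)}\qquad(x\in S).
\end{equation}
Call a map $V^d\to\widehat V$ \emph{degenerate} if it is a sum of maps that each omit some coordinate. The following claim is an argument of Gowers \cite{Gow}.

\begin{claim}
There are a set $H\subseteq S\times S$ of large density in $V^d\times V^d$ and degenerate maps $\lambda_\kappa$, $\kappa\in V^d$, such that $\phi(z+\kappa)-\phi(z)=\lambda_\kappa(z)$ whenever $(z,z+\kappa)\in H$.
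\end{claim}
\begin{proof}
For $h\in V^d$ and $\omega\in\{0,1\}^d$, put $\omega h=(\omega_jh_j)_j$ and $\phi_h(x)=\sum_\omega(-1)^{|\omega|}\phi(x+\omega h)$. Average \eqref{eq:freq} against $1_S(x)$, and remove $b$ by applying Cauchy--Schwarz in each $x_j$. We find that, for a large fraction of pairs $(x,h)$, the box $\{x+\omega h\}_\omega$ lies in $S$ and $\Delta_hf$ has a large Fourier coefficient at $\pm\phi_h(x)$. By Parseval's identity there are at most $\delta^{-O(1)}$ such frequencies for each $h$. One more application of Cauchy--Schwarz gives a large fraction of triples $(x,\kappa,h)$ for which the boxes at $x$ and at $x+\kappa$ lie in $S$ and $\phi_h(x+\kappa)=\phi_h(x)$.

For each $\kappa$, fix the $x$ that admits the most $h$. For these $h$, put $z=x+h$ and place $(z,z+\kappa)$ in $H$. In the equation $\phi_h(x+\kappa)=\phi_h(x)$, every term with $\omega\ne(1,\dots,1)$ omits a coordinate of $z$. These terms define $\lambda_\kappa$.
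\end{proof}

View $H$ as a bipartite graph between two copies of $V^d$. We use the path lemma behind the Balog--Szemer\'edi--Gowers theorem \cite[Section 6.4]{TV}: a bipartite graph of density $\alpha$ has subsets of its two sides, each of density at least $(\alpha/2)^{O(1)}$, such that for any two vertices in opposite subsets at least an $(\alpha/2)^{O(1)}$ fraction of the possible walks of length three between them are present. Joining two such walks gives a set $\Gamma\subseteq S$ of large density and a large $\beta>0$ such that, for \emph{all} $x,x'\in\Gamma$, the density $W(x,x')$ of walks of length six from $x$ to $x'$ is at least $\beta$. Define
\[
\chi(u)=\E_x1_\Gamma(x)\,c(x)\,b(x,u-\Sigma x)\,\e\big(\phi(x)\cdot(u-\Sigma x)\big).
\]
By \eqref{eq:freq}, $\E f\chi$ is large. Fix $h\in V$. With $y=u-\Sigma x$, we have
\[
\Delta_h\chi(u)=\E_\kappa\E_x1_\Gamma(x)1_\Gamma(x+\kappa)\,b_{\kappa,h}(x,y)\,\e\big((\phi(x+\kappa)-\phi(x))\cdot y\big),
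\]
where $b_{\kappa,h}$ is a cylinder product in the $D$ variables $x_1,\dots,x_d,y$. For $x,x+\kappa\in\Gamma$, multiply the integrand by
\[
\beta=\E_{\kappa_1,\dots,\kappa_5}\frac{\beta}{W(x,x+\kappa)}\,1\big[x,\ x+\kappa_1,\ \dots,\ x+\kappa_5,\ x+\kappa\text{ is a walk}\big].
\]
Now fix $\kappa,\kappa_1,\dots,\kappa_5$. The inserted weight lies in $[0,1]$ and omits $y$. On its support, $\phi(x+\kappa)-\phi(x)$ agrees with one fixed degenerate map of $x$, as we see by summing the claim along the six edges. The integrand is therefore a cylinder product. By Lemma \ref{lem:dual}(ii), $\beta\Delta_h\chi\in\cD_D$. Hence $\sqrt\beta\,\chi$ is $D$-pure. \qed

\subsection{True Complexity: Proof of Theorem \ref{thm:main}}\label{sec:main}

\restate{thm:main}{For a system of finite complexity, control of $L_0$ by $U^t$, polynomial control, and the existence of a witness of order $\max(m,t+1)$ are equivalent.}

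Clearly (b) implies (a). Most of the work goes into showing that (c) implies (b), and we start with the algebraic ingredient.

An \emph{array} over $B$ is a finitely supported sequence $M=(M_1,M_2,\dots)$ in $B$. Its value is the ordered product $\val(M)=\prod_a\gen{M_a}^{(-1)^a}$. Arrays form an Abelian group, so we may speak of cubes of arrays.

\begin{lemma}\label{lem:fill}
Let $L_i:B\to B_i$ $(1\le i\le m)$ be homomorphisms of Abelian groups, and let $w\in F(B)$ satisfy $L_iw\in F_n(B_i)$ for all $i$. Let $Z_i$ be the set of arrays over $B_i$ with value in $F_n(B_i)$. Then there are finitely many arrays $\Theta$ over $B$ of value $w$, and integers $c_\Theta$, such that for every $i$
\[
[0]-\sum_\Theta c_\Theta[L_i\Theta]
\]
is an integer combination of $n$-cubes with all vertices in $Z_i$.
\end{lemma}
\begin{proof}
Suppose not. Homomorphisms to $\T$ separate points from subgroups in any Abelian group. So there are functions $\psi_i:Z_i\to\T$ that annihilate the $n$-cubes in $Z_i$ and satisfy
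\[
\sum_i\psi_i(L_i\Theta)=0\quad\text{whenever }\val(\Theta)=w,\qquad\qquad\sum_i\psi_i(0)\ne0.
\]
Fix non-principal ultrafilters $\mathcal U_+$ on the even and $\mathcal U_-$ on the odd positive integers. For a string $v=((b_j,\epsilon_j))_{j=1}^J$ over $B_i$ with value in $F_n$, put
\[
\tilde\psi_i(v)=\lim_{a_1\to\mathcal U_{\epsilon_1}}\cdots\lim_{a_J\to\mathcal U_{\epsilon_J}}\psi_i(M),
\]
where $a_1<\dots<a_J$ and $M$ has $b_j$ in position $a_j$ and zeros elsewhere. For all other strings put $\tilde\psi_i(v)=0$. Deleting zero letters does not change $\tilde\psi_i$. So it extends additively to the free associative ring $\mathcal A_i$ on the nonzero signed letters, in which zero letters stand for $1$. We have $\tilde\psi_i(1)=\psi_i(0)$, and
\begin{equation}\label{eq:strings}
\sum_i\tilde\psi_i(L_iv)=0\qquad\text{for every string $v$ over $B$ of value $w$.}
\end{equation}
Let $\mathcal J_i$ be the span of the sums $\sum_\omega(-1)^{|\omega|}v(\omega)$, taken over the $n$-cubes of strings whose values are all congruent modulo $F_n$. This is a two-sided ideal of $\mathcal A_i$, and $\tilde\psi_i$ vanishes on it.

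For $b\in B_i$, let $x=(b,+)$ and $y=(b,-)$. The cube of strings $\prod_{j=1}^n(\omega_jb,+)(\omega_jb,-)$ shows that $(1-xy)^n\in\mathcal J_i$. Similarly $(1-yx)^n\in\mathcal J_i$. Hence $x$ is invertible modulo $\mathcal J_i$, with inverse
\[
x^*=y\sum_{j=0}^{n-1}(1-xy)^j,
\]
and $\gen b\mapsto x$ defines a homomorphism $\rho_i:F(B_i)\to(\mathcal A_i/\mathcal J_i)^\times$.

For any string $v$, let $v^\sharp$ be obtained by replacing each negative letter with the corresponding expression $x^*$ and expanding. Then $v^\sharp$ is an integer combination of strings that all have the same value as $v$. The recipe depends only on the signs of $v$, so it commutes with homomorphisms applied to the letters. Over $B_i$, the class of $v^\sharp$ modulo $\mathcal J_i$ is $\rho_i$ of the value of $v$.

Let $g\in F_n(B_i)$, and let $v(\omega)$ be a cube of strings that defines it. Then $\sum_\omega(-1)^{|\omega|}v(\omega)^\sharp$ is a combination of alternating sums over cubes of strings with values in $F_n$, so it lies in $\mathcal J_i$. It is also congruent to $\pm(\rho_i(g)-1)$. Hence $\rho_i(g)=1$.

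Finally, take a string $v$ over $B$ of value $w$. Then $L_i(v^\sharp)\equiv\rho_i(L_iw)=1$ modulo $\mathcal J_i$. Applying \eqref{eq:strings} to the strings in $v^\sharp$ gives $\sum_i\psi_i(0)=0$, a contradiction.
\end{proof}

The next proposition is the inductive step. It does not need finite complexity.

\begin{proposition}\label{prop:lower}
Let $D\ge t$, and let $\cL$ be a system of surjective matrices with a witness of order $D+1$. Then there is a system $\cL'$ of surjective matrices, with the same $r_0$ and with a witness of order $D+1$, that has the following property. If $f_0:G^{r_0}\to\D$ and $f_1,\dots,f_m\in\cD_{D+1}$ satisfy $|\Lambda_\cL(f_0,\dots,f_m)|\ge\delta$, then $\Lambda_{\cL'}(f_0,f'_1,\dots,f'_{m'})$ is large for some $f'_1,\dots,f'_{m'}\in\cD_D$.
\end{proposition}
\begin{proof}
Let $w$ be the witness. Pure means $D$-pure. Call a function $\Psi$ \emph{low} if $\beta\Psi\in\cD_D$ for some large $\beta>0$.

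\medskip\noindent\emph{Step 1: passing to pure functions.}
Take $i=1,\dots,m$ in turn. Write the current average as $\E f_ig_i$, where $g_i$ is the conditional expectation of the other factors given $L_iX$. By Lemma \ref{lem:dual}(iv), $\norm{g_i}_{U^{D+1}}$ is large. So Theorem \ref{thm:pure} lets us replace $f_i$ by a pure $\chi_i$. After these replacements, $\Lambda(f_0,\chi_1,\dots,\chi_m)$ is large.

The product $\Phi=\prod_{i\ge1}\chi_i\circ L_i$ is pure. Let $g_0$ be its conditional expectation given $L_0X$. By Lemma \ref{lem:pure},
\[
|\Lambda(f_0,\chi_1,\dots,\chi_m)|^2\le\E|g_0|^2=\E\,(\overline{g_0}\circ L_0)\,\Phi\le\norm{g_0}_{U^{D+1}}.
\]
Hence there is also a pure $\chi_0$ for which $\Lambda(\chi_0,\chi_1,\dots,\chi_m)$ is large. In particular every $\E|\chi_i|^2$ is large, and by Lemma \ref{lem:pure} so is every $\norm{\chi_i}_{U^{D+1}}$.

\medskip\noindent\emph{Step 2: formal sums.}
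Let $\mu\in\bigoplus_{i=0}^m\Z[R^{r_i\times\ell}]$. A \emph{realization} of $\mu$ is a product of $O(1)$ factors
\[
\Psi(X)=\prod_j\chi_{i_j}^{\epsilon_j}(M_jX+v_j),\qquad X\in G^\ell,
\]
with arbitrary shifts $v_j$, such that $\sum_{j:i_j=i}\epsilon_j[M_j]$ is the $i$-th component of $\mu$ for every $i$. The factors in a realization of $0$ pair off into derivatives of pure functions, so every realization of $0$ lies in $\cD_D$. For $A\in R^{k\times\ell}$, let $\xi_A=([L_iA])_{i=0}^m$.

\begin{claim}\label{claim:formal}
Let $\mu$ be a signed sum of $O(1)$ terms, each of which is some $\xi_A$ or a $(D+1)$-cube in one component. Then $\mu$ has a realization with large mean that uses only the matrices in these terms. Moreover, every realization of $\mu$ is low.
\end{claim}
\begin{proof}
For uniformly random $Y$, the expected mean of $\prod_i\chi_i(L_iAX+L_iY)$ is $\Lambda(\chi_0,\dots,\chi_m)$. For a cube in component $i$, use the shifts $v+\omega\cdot h$ with $v,h$ uniformly random. The expected mean is then $\norm{\chi_i}_{U^{D+1}}^{2^{D+1}}$. So each term has a realization with large mean. Signs are handled by conjugation, and sums by the identity $\E_Y\E_X\Psi(X)\Psi'(X+Y)=\E\Psi\cdot\E\Psi'$. This proves the first assertion.

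Now let $\Psi$ and $\Psi'$ realize $\mu$, with $\E\Psi$ large. Then $\overline{\E\Psi}\cdot\Psi'(X)=\E_Y\Psi'(X)\overline{\Psi(X+Y)}$ is an average of realizations of $0$.
\end{proof}

We apply the claim twice, each time to a signed sum that depends only on $\cL$, $w$ and $D$.

\medskip\noindent\emph{Step 3: $\chi_0$ is low.}
Let $\ell=r_0D$, and let $E_1,\dots,E_D\in R^{r_0\times\ell}$ be the coordinate projections. Pad the letters of $w$ with zero columns, and let $\sigma$ be a right inverse of $L_0$. Put
\[
\nu=\ab(w)\prod_{j=t+1}^D([\sigma E_j]-[0])\in\Z[R^{k\times\ell}].
\]
The tuple $(L_i\nu)_i$ is a signed sum of terms $\xi_A$. Since $w$ is a witness, $L_i\nu\in I^{D+1}$ for $i\ge1$, and $L_0\nu\equiv\prod_{j=1}^D([E_j]-[0])$ modulo $I^{D+1}$. So Claim \ref{claim:formal} applies to this $D$-cube, placed in component $0$. It shows that
\[
\Psi(x)=\prod_{\omega\in\{0,1\}^D}\chi_0^{(-1)^{D-|\omega|}}(\omega\cdot x+v_\omega),\qquad x\in(G^{r_0})^D,
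\]
is low for all shifts $v_\omega$. By averaging, we can choose the shifts so that $\E|\Psi|^2\ge(\E|\chi_0|^2)^{2^D}$.

Apply Lemma \ref{lem:dual}(iii) to a large multiple of $\overline\Psi$. It shows that $\Psi$ has large correlation with a cylinder product. Every factor of $\Psi$ with $\omega\ne(1,\dots,1)$ omits a variable and can be absorbed into that product. By Lemma \ref{lem:dual}(ii), $\E\chi_0\eta$ is then large for some $\eta\in\cD_D$. So $\chi_0$ is low, by Lemma \ref{lem:pure}.

\medskip\noindent\emph{Step 4: the new system.}
Apply Lemma \ref{lem:fill} with $n=D+1$, $B=R^{k\times s}$ and $B_i=R^{r_i\times s}$. All the arrays that it produces are supported on the first $N$ positions, for some $N$. We regard them as matrices with $sN$ columns, and put $k'=k+sN$. Pad the letters of $w$ with zero rows, let $e_a\in R^{k'\times s}$ be the inclusion of the $a$-th new block, and set
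\[
w'=w\cdot\Big(\prod_{a=1}^N\gen{e_a}^{(-1)^a}\Big)^{-1}\in F(R^{k'\times s}).
\]
For a block matrix $(L_i\,|\,M)\in R^{r_i\times k'}$, we have
\[
(L_i\,|\,M)\,w'=L_iw\cdot\val(M)^{-1}.
\]
Call the matrix \emph{admissible} if this word lies in $F_{D+1}$. This is the case when $i\ge1$ and $M\in Z_i$. It is also the case for every $i\ge0$ when $M=L_i\Theta$ with $\val(\Theta)=w$, because the word is then trivial. On the other hand, $L'_0=(L_0\,|\,0)$ satisfies $L'_0w'=L_0w$. So $w'$ is a witness of order $D+1$ for any system that consists of $L'_0$ followed by admissible matrices. All of these matrices are surjective.

Lemma \ref{lem:fill} provides a signed sum $\mu$, made of terms $\xi_{(\mathrm{Id}|\Theta)}$ and of $(D+1)$-cubes, whose $i$-th component is $-[(L_i\,|\,0)]$ for every $i\ge1$. Every matrix in these terms is admissible. Let $\cL'$ consist of $L'_0$, these matrices, and the matrices $(L_i\,|\,0)$ with $i\ge1$. This system does not depend on $G$ or on the functions.

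Let $\Psi$ be the realization of $\mu$ with large mean given by Claim \ref{claim:formal}. By averaging, there is a $Y\in G^{k'}$ such that
\[
\E_{X\in G^{k'}}f_0(L'_0X)\,\Psi(X+Y)\prod_{i=1}^m\chi_i\big((L_i\,|\,0)X\big)
\]
is large. For $i\ge1$, the function $\chi_i$ occurs at each matrix as often conjugated as unconjugated, so these occurrences multiply to an element of $\cD_D$. The $O(1)$ occurrences of $\chi_0$ lie in $\cD_D$ after multiplication by a large constant, by Step 3. Collecting the factors at each matrix gives the functions $f'_1,\dots,f'_{m'}$.
\end{proof}

\begin{proof}[Proof that (c) implies (b)]
Let $n=\max(m,t+1)$, suppose that $\Lambda\ne0$, and put $\delta=|\Lambda|/2$. Fix $i\ge1$, and list the indices other than $i$ as $j_1,\dots,j_n$, with repetitions if necessary. By finite complexity, there are matrices $\sigma_a$ with $L_i\sigma_a=\mathrm{Id}$ and $L_{j_a}\sigma_a=0$. The conditional expectation $g_i$ of the other factors given $L_iX$ satisfies
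\[
g_i(x_1+\dots+x_n)=\E_{X\in\ker L_i}\ \prod_{j\ne i}f_j\Big(L_j\Big(X+\sum_a\sigma_ax_a\Big)\Big),
\]
so $g_i\in\cD_n$. Replacing $f_i$ by $\overline{g_i}$ turns $\Lambda$ into $\E|g_i|^2\ge|\Lambda|^2$. We do this for $i=1,\dots,m$ in turn.

Next apply Proposition \ref{prop:lower} for $D=n-1,n-2,\dots,t$, using that a witness of order $D+1$ is also one of order $D$. We reach a large average in which all functions other than $f_0$ lie in $\cD_t$. By Lemma \ref{lem:dual}(i) and (iv), this average is at most $\norm{f_0\circ L'_0}_{U^t}=\norm{f_0}_{U^t}$ in modulus. Thus $\norm{f_0}_{U^t}\ge(|\Lambda|/2)^C$. To remove the factor $2$, apply this to the tensor powers $f_i^{\otimes N}$ over $G^N$ and let $N\to\infty$.
\end{proof}

For the remaining implication we use a simple observation.

\begin{claim}\label{claim:determined}
Suppose that $|f_0|=1$ and that $f_0(L_0X)$ is determined by $\Pi_1(L_1X),\dots,\Pi_m(L_mX)$, where $\Pi_i$ takes at most $K_i$ values. Then $|\Lambda|\ge1/(K_1\cdots K_m)$ for some indicator functions $f_1,\dots,f_m$.
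\end{claim}
\begin{proof}
In $1=\E f_0(L_0X)\overline{f_0(L_0X)}$, expand the second factor over the level sets of the $\Pi_i$.
\end{proof}

\begin{lemma}\label{lem:obstruction}
Let $\cL$ have finite complexity, let $\bar R$ be a finite quotient ring of $R$, and let $\pi_i:F(\bar R^{r_i\times s})\to Q_i$ be homomorphisms onto finite groups. Suppose that $(\pi_0(w_0),1,\dots,1)$ does not lie in the group
\[
Y=\big\{(\pi_i(L_iw))_{i=0}^m:w\in F(\bar R^{k\times s})\big\}.
\]
Then $U^t$ does not control $L_0$.
\end{lemma}
\begin{proof}
Take $G=(\bar R^s)^N$, so that $G^r=(\bar R^{r\times s})^N$ and each $L_i$ acts coordinatewise. Define $\Pi_i:G^{r_i}\to Q_i$ by $\Pi_i(x)=\pi_i(\gen{x_1}\cdots\gen{x_N})$. Then $(\Pi_i(L_iX))_i\in Y$ for all $X$.

The subgroup $K=\{y:(y,1,\dots,1)\in Y\}$ is normal in $Q_0$, because $Y$ projects onto $Q_0$. Since $\pi_0(w_0)\notin K$, there is a unimodular function $\Phi$ on $Q_0/K$ with $\Phi(\pi_0(w_0)y)=\zeta\,\Phi(y)$ for a constant $\zeta\ne1$. Put $f_0=\Phi\circ\Pi_0$. The coset $\Pi_0(L_0X)K$ is determined by the $\Pi_i(L_iX)$ with $i\ge1$. So Claim \ref{claim:determined} gives functions for which $|\Lambda|$ is bounded below independently of $N$.

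For uniformly random $x,h_1,\dots,h_t\in G^{r_0}$, the tuple $(\Pi_0(x+\omega\cdot h))_\omega$ is a product of $N$ independent, identically distributed elements of $Q_0^{\{0,1\}^t}$. Their support contains the identity. Hence the law of the product converges to the uniform measure on the subgroup generated by that support. This subgroup contains the tuple of values of every $t$-cube of strings. As $w_0\in F_t$, it contains $(1,\dots,1,\pi_0(w_0))$. Translation by this element multiplies the integrand of $\norm{f_0}_{U^t}^{2^t}$ by $\zeta$. Therefore $\norm{f_0}_{U^t}\to0$ as $N\to\infty$.
\end{proof}

\begin{proof}[Proof that (a) implies (c)]
Suppose that there is no witness of order $n=\max(m,t+1)$. If $R$ is finite, apply Lemma \ref{lem:obstruction} with $\bar R=R$ and $Q_i=Q_n(R^{r_i\times s})$.

Now let $R=\Z[1/q]$. Multiplying all the $L_i$ by one power of $q$ affects neither (a) nor (c), so we may take them to be integer matrices. The group $\Gamma=\prod_iQ_n(\Z^{r_i\times s})$ is finitely generated and nilpotent. Let $Y_\Z\le\Gamma$ be the image of $F(\Z^{k\times s})$, and let $\gamma=(w_0,1,\dots,1)$.

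No power $\gamma^{q^j}$ lies in $Y_\Z$. Otherwise, take a word that maps to it, and multiply the first $r_0$ columns of each letter by $q^{-j}$. The result is a witness, because $q^j([q^{-j}E_1]-[0])\equiv[E_1]-[0]$ modulo $I^2$.

We use the following separability theorem. In a finitely generated nilpotent group, if no power $\gamma^{q^j}$ lies in a given subgroup, then some homomorphism to a finite group of order coprime to $q$ maps $\gamma$ outside the image of that subgroup. (The elements with such a power in the subgroup form a subgroup \cite{Hall}. It is isolated with respect to the primes dividing $q$, and is therefore separable in this sense by \cite{Sok}.) Let $\pi$ be such a homomorphism for $Y_\Z$, and let $M$ be the order of its target.

If $g$ is a sequence in a group of order $M$ and $\partial_1g$ has period $P$, then $g$ has period $PM$. On each factor of $\Gamma$, the sequences $a\mapsto\pi\gen{b+ah}$ have trivial $n$-th derivative by Lemma \ref{lem:words}, so they have period $M^n$. Hence the restrictions of $\pi$ to the factors induce homomorphisms $\pi_i$ on $F(\bar R^{r_i\times s})$, where $\bar R=\Z/M^n\Z$. Let $Q_i$ be the image of $\pi_i$. If $(\pi_0(w_0),1,\dots,1)$ belonged to $Y$, then multiplying its coordinates would give $\pi(\gamma)\in\pi(Y_\Z)$. So Lemma \ref{lem:obstruction} applies.
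\end{proof}

\subsection{Prime Fields: Proof of Theorem \ref{thm:prime}}\label{sec:prime}

\restate{thm:prime}{For linear forms over $\F_p$, control, polynomial control, the degree bound (c) and the $p$-adic condition (d) are equivalent.}

Again (b) implies (a). If (c) fails, then the functions $f_i=\e(P_i)$ satisfy $\Lambda=1$ and $\norm{f_0}_{U^t}<1$, and their tensor powers violate (a).

Suppose that (d) fails. By duality there are $c_0,\dots,c_m\in\T$ of $p$-power order, with $c_0\ne0$, such that $\sum_iv_ic_i=0$ for every vector $v$ listed in (d). The functions $P_i(y)=\tau(y_1\cdots y_t)c_i$ on $\F_p^t$ then satisfy $\sum_iP_i(L_iX)\equiv0$. The derivative of $P_0$ at $0$ in the $t$ coordinate directions is $c_0\ne0$, so (c) fails.

It remains to show that (d) implies (b). Condition (d) forces $L_0$ to be nonzero and not a multiple of another form. Among $L_1,\dots,L_m$, discard the zero forms and merge proportional forms by multiplying their functions. This preserves (d). If no form other than $L_0$ remains, then (b) is trivial. Otherwise the system has finite complexity, and by Theorem \ref{thm:main} it suffices to construct a witness of each order $n>t$.

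Here $r_0=1$ and $s=t$. Let $Q=Q_n(\F_p^t)$, which is a finite $p$-group. For $b\in\F_p^t$, let $d_b$ be the endomorphism of $Q$ induced by coordinatewise multiplication by $b$.

\begin{claim}
There is a $g\in Q$ such that $\ab(g)\equiv\ab(w_0)\pmod{I^{t+1}}$ and $d_b(g)=g^{\tau(b_1\cdots b_t)}$ for all $b\in\F_p^t$.
\end{claim}
\begin{proof}
Let $H=\{g\in Q:d_b(g)=1\text{ whenever }b_1\cdots b_t=0\}$. This subgroup contains $w_0$, and it is invariant under $T=(\F_p^\times)^t$. The polynomial $y_1\cdots y_t$ annihilates $I^n$, so $\gen y\mapsto y_1\cdots y_t$ defines a homomorphism $\nu:Q\to\F_p$. It satisfies $\nu(w_0)=1$ and $\nu(d_bg)=b_1\cdots b_t\,\nu(g)$.

Let $H'$ be a minimal $T$-invariant subgroup of $H$ on which $\nu$ is nonzero. Since $p\nmid|T|$, Maschke's theorem gives an invariant line in the Frattini quotient of $H'$ that is complementary to the kernel of $\nu$. By minimality, the preimage of this line is all of $H'$. So $H'$ is cyclic, and it has a generator $g$ with $\nu(g)=1$. An element $b\in T$ acts on $H'$ as a power map. Its exponent is a $(p-1)$-th root of unity modulo $|H'|$ and is congruent to $b_1\cdots b_t$ modulo $p$, so it equals $\tau(b_1\cdots b_t)$. For $b\notin T$, the required formula holds because $g\in H$.

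Let $z_j$ be the map that sets the $j$-th coordinate to zero. Each $z_j$ kills $\ab(g)$ modulo $I^{t+1}$, so $\ab(g)$ is fixed by $\prod_j(1-z_j)$ modulo $I^{t+1}$. This operator sends $[y]$ to $\prod_j([y_jE_j]-[0])\equiv y_1\cdots y_t\ab(w_0)$. As $p\ab(w_0)\in I^{t+1}$, we get $\ab(g)\equiv\nu(g)\ab(w_0)=\ab(w_0)$.
\end{proof}

Fix a word that represents $g$. For $x=(x_1,\dots,x_t)\in(\F_p^k)^t$, let $w_x$ be the image of this word under the homomorphism $\F_p^t\to\F_p^{k\times t}$, $y\mapsto(y_1x_1,\dots,y_tx_t)$. Composing this homomorphism with $L_i$ gives coordinatewise multiplication by $(L_i(x_j))_j$. Hence, in $Q$,
\[
L_iw_x=g^{\tau(L_i(x_1)\cdots L_i(x_t))}.
\]
Let $c_x$ be integers congruent modulo $|Q|$ to the coefficients provided by (d), and put $w=\prod_xw_x^{c_x}$. In $Q$ we have $L_0w=g$, and $L_iw=1$ for $i\ge1$. So $w$ is a witness of order $n$. \qed

\subsection{Matrix Coefficients: Proof of Theorem \ref{thm:matrix}}\label{sec:matrix}

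\restate{thm:matrix}{For some system of finite complexity over $\F_2$, the functional equation forces $\deg P_0\le1$, but $U^2$ does not control $L_0$.}

Take variables $x_1,\dots,x_5,z_1,\dots,z_5\in G=\F_2^N$. To each $i\in\{1,2\}$ and $j\in\{3,4,5\}$, attach the three pairs
\[
(x_i+x_j,\ z_i+z_j),\qquad(x_i,z_j),\qquad(x_j,z_i).
\]
Any bilinear form $\beta$ sums over these pairs to $\beta(x_i,z_i)+\beta(x_j,z_j)$. Let $\mathcal K$ be the family of the $54$ maps $G^{10}\to G^4$ that consist of a pair attached to $(1,j)$ followed by a pair attached to $(2,j')$, where $j\ne j'$. For each $K\in\mathcal K$, take new variables $Y_K\in(G^4)^5$. The system consists of $L_0=x_3+z_3$ and the maps $K+\omega\cdot Y_K$, for $K\in\mathcal K$ and $0\ne\omega\in\F_2^5$. The new variables give it finite complexity.

We first solve the functional equation. Fix $h,h'\in G$. Let $\nabla_v$ be the additive derivative in $x_v$ in direction $h$, followed by the additive derivative in $z_v$ in direction $h'$. Put
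\[
\nabla=\nabla_1+\nabla_2-\nabla_3-\nabla_4-\nabla_5.
\]
The operator $\nabla_v$ kills every function of $K+\omega\cdot Y_K$, unless $K$ involves both $x_v$ and $z_v$. That happens only when $K$ contains a pair $(x_i+x_j,z_i+z_j)$ with $v\in\{i,j\}$, and then $\nabla_i$ and $\nabla_j$ act identically. So $\nabla$ kills every term of $\sum_iP_i(L_iX)$ with $i\ge1$. It sends $P_0(x_3+z_3)$ to minus the second derivative of $P_0$ in the directions $h,h'$. Hence every solution has $\deg P_0\le1$.

We now construct the functions. Write $x(a)$ for the $a$-th coordinate of $x\in\F_2^N$, and $|x|$ for its Hamming weight. Define the four-linear form
\[
T(x,z,x',z')=\sum_{a<b}x(a)x'(b)\big(z(a)z'(b)+z(b)z'(a)\big)\in\F_2.
\]
By the Cauchy--Binet formula, $T(x,z,x',z')+T(x',z',x,z)=(x\cdot z)(x'\cdot z')+(x\cdot z')(x'\cdot z)$. Let
\[
\Pi(x,z,x',z')=\big(T(x,z,x',z'),\ x\cdot z,\ x\cdot z',\ |x|\bmod4,\ |z|\bmod4\big).
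\]
This is a polynomial map of degree at most $4$ into a group of order $2^7$. So $\Pi(K)$ is determined by the values $\Pi(K+\omega\cdot Y_K)$ with $\omega\ne0$.

Put $u_{vv'}=x_v\cdot z_{v'}$. The values $\Pi(K)$, $K\in\mathcal K$, determine $u_{11}+u_{jj}$ and $u_{jj'}$ for distinct $j,j'\in\{3,4,5\}$. They also determine $|x_3|$ and $|z_3|$ modulo $4$, and the sum
\[
\sum_{K\in\mathcal K}T(K)=\sum_{j\ne j'}\ \sum_{v\in\{1,j\}}\ \sum_{v'\in\{2,j'\}}T(x_v,z_v,x_{v'},z_{v'})=\sum_{j<j'}(u_{jj}u_{j'j'}+u_{jj'}u_{j'j}).
\]
The last equality holds because each term with $v=1$ or $v'=2$ occurs an even number of times. Since
\[
\sum_{j<j'}u_{jj}u_{j'j'}=u_{33}+(u_{33}+u_{44})(u_{33}+u_{55}),
\]
they determine $u_{33}$, and hence $|x_3+z_3|\equiv|x_3|+|z_3|+2u_{33}\pmod4$.

Let $f_0(y)=\e(|y|/4)$. By Claim \ref{claim:determined}, there are functions $f_1,\dots,f_m$ for which $|\Lambda|$ is bounded below independently of $N$. But $\norm{f_0}_{U^2}^4=2^{-N}$. \qed

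\end{document}
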